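# On Succinct Convex Greedy Drawings of 3-Connected Planar Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** A straight-line drawing is *greedy* if, for any two vertices $s\ne t$, some neighbor of $s$ is closer to $t$ than $s$ is. It is *succinct* if its Cartesian coordinates are integers with polylogarithmically many bits.

We study whether greedy drawings of 3-connected planar graphs can be planar and succinct at the same time. We show that every such graph with $n$ vertices has a strictly convex greedy drawing on a grid of side $n^{O(\log\log n)}$, so $O(\log n\log\log n)$ bits per vertex suffice. Moreover, a memoryless local rule finds routes of constant detour in these drawings. The construction rests on a balanced decomposition that preserves 3-connectivity. Whether a grid of polynomial size suffices remains open.

## 1 Introduction

A drawing of a network is easy to navigate if every destination can be reached by heading towards it. This is useful for a person reading the drawing, and it lets a node forward messages without a routing table. Several drawing conventions make the idea precise, among them *greedy* drawings [18] and *self-approaching* and *increasing-chord* drawings [1]. Ideally, such a drawing also has no crossings and short coordinates. In this paper, all drawings are straight-line and all distances are Euclidean.

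Papadimitriou and Ratajczak [16] conjectured that every 3-connected planar graph has a greedy drawing, and even a convex one. The first statement was proved by Leighton and Moitra [13] and by Angelini et al. [3], with drawings that may have crossings. Dhandapani [7] obtained planar greedy drawings of triangulations, and Da Lozzo et al. [5] obtained them for all 3-connected planar graphs. None of these results comes with a subexponential bound on the area.

For routing, the coordinates must fit into a message header. Short labels have been achieved in the hyperbolic plane [9], by a special encoding of points [11], and with a non-Euclidean distance [21]. With Cartesian coordinates, exponential area is necessary for some trees [2] and for some of the cactuses on which the first proofs are based [17]; see also Open Problem 25 in [8]. Cao et al. [4] claimed an exponential lower bound for planar greedy drawings of subdivisions of 3-connected plane graphs. Da Lozzo et al. [6] refuted this claim and drew Halin graphs on a small grid. They asked whether succinctness and planarity can be combined for all 3-connected planar graphs, and specifically whether there are planar, possibly convex, greedy drawings on a polynomial grid.

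A greedy path may also have a large *detour*, which is the ratio of its length to the distance of its ends. Self-approaching paths have bounded detour, and Alamdari et al. [1] asked for drawings in which local routing finds such paths. Nöllenburg et al. [15] constructed increasing-chord drawings of triangulations, which have crossings and exponential area. For planar 3-trees they obtained plane drawings, using $\alpha$-Schnyder drawings. However, these require exponential area in the worst case for every fixed $\alpha<60^\circ$ [6].

**Contribution.** We prove the following results.

1. A 3-connected plane graph with a triangular outer face can be split into at most three parts, each smaller by a constant factor, so that contracting any two of them leaves a 3-connected graph (Sect. 3).
2. Every 3-connected plane graph has a strictly convex greedy drawing on a grid of side $n^{O(\log\log n)}$ (Sect. 4). Hence succinctness is compatible with planarity, and even with convexity. The bound misses the polynomial grid asked for in [6] by a factor $\log\log n$ in the exponent. The statement includes the convex form of the conjecture in [16], but our concern is the size.
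3. In the same drawings, a local rule finds greedy paths of detour at most 40 (Sect. 5).

We build on several earlier ideas. Three families of edges with directions about $120^\circ$ apart are the hallmark of Schnyder drawings [19] and were used for routing in [7, 15]. Shrinking recursive subdrawings to tiny clusters goes back to [3, 13]. Nested cycles are drawn along three spokes in [6], and our clusters arrange themselves similarly. Planarity will follow from the theorem of Tutte and Floater.

## 2 Preliminaries

We write $|uv|$ for the distance of two points and identify directions with angles. Angles that occur as numerical factors are measured in radians. A drawing is *strictly convex* if it is planar and every face, including the outer one, is bounded by a strictly convex polygon.

A vertex set is *connected* or *2-connected* if the subgraph it induces is. A single edge counts as 2-connected. The *neighbors* of a set are the vertices outside it that are adjacent to it. An *ear* of a set $S$ is a path with distinct ends in $S$ whose interior is nonempty and disjoint from $S$. Adding an ear preserves 2-connectivity. A connected set disjoint from $S$ with two neighbors in $S$ contains the interior of an ear.

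The next two facts are standard; see, e.g., [14]. Both concern 3-connected plane graphs.

**Fact 1.** *Every face is bounded by an induced cycle whose removal leaves a connected graph. Two faces share nothing, one vertex, or one edge.*

**Fact 2.** *If the vertices are partitioned into two connected sets, the edges between them form a cycle in the dual. Thus every face meeting both sets is bounded by two consecutive such edges and one path in each set. If the vertices are partitioned into three connected, pairwise adjacent sets, the edges between each two of them form a dual path, and the three paths have the same end faces.*

**Fact 3** (Tutte [20], Floater [10]; see [12] for this form). *Draw the outer cycle of a 3-connected plane graph as a strictly convex polygon. If every other vertex lies in the interior of the convex hull of its neighbors, the drawing is strictly convex.*

A *patch* is a 3-connected plane graph whose outer face is a triangle $p_0p_1p_2$. These three vertices are its *apexes* and all others are *inner*. The inner vertices form a connected set by Fact 1. A *triple* $(T_0,T_1,T_2)$ of a patch consists of disjoint connected sets with $p_i\in T_i$.

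**Observation 1.** *(i) Every nonempty set of inner vertices has at least three neighbors. (ii) Two disjoint connected sets outside a triple cannot both be adjacent to all of $T_0,T_1,T_2$.*

For (ii), note that an extra vertex in the outer face would complete a $K_{3,3}$ minor.

## 3 Balanced Decompositions of Patches

Our drawings are built recursively, so we need to split a patch into smaller patches. We first describe the partitions that achieve this, and then show that they can be balanced.

### 3.1 Proper triples

**Definition 1.** A *lobe* of $T_i$ is a component of $T_i-x$ that does not contain $p_i$, for some $x\in T_i$. It is *bad* if it is not adjacent to both other sets of the triple. An inner vertex of $T_i$ is *good* if it lies in no bad lobe. A triple is *proper* if it covers all vertices and has no bad lobe.

**Lemma 1.** *Let $(T_0,T_1,T_2)$ be proper and $T_0\ne\{p_0\}$. Contracting $T_1$ and $T_2$ and deleting parallel edges yields a patch with inner vertices $T_0-p_0$.*

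*Proof.* We keep the three outer edges. Suppose that deleting two vertices disconnects the result. Then some component $X$ contains no apex. By Observation 1(i), the deleted vertices are not both in $T_0$. Since $T_0$ is connected, one of them is. Thus $X$ is a lobe adjacent to at most one of $T_1,T_2$, a contradiction. ∎

Enlarging the sets of a triple keeps good vertices good. Indeed, a lobe of the larger set that contains an old vertex $v$ contains a lobe of the old set with $v$ in it. The next lemma shows that it is enough to find good vertices.

**Lemma 2.** *For every triple there is a proper triple in which each good vertex of the former belongs to the set with the same index.*

*Proof.* Enlarge the triple until it covers all vertices. Let $X$ be a bad lobe of $T_0$, cut off by $x$. By Observation 1(i), it is adjacent to exactly one other set, say $T_1$. We move $X$ to $T_1$. All sets remain connected, and nothing changes for the lobes of $T_2$.

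Let $v\in T_0$ be good and let $Y\ni v$ be a lobe of $T_0\setminus X$. If $x\notin Y$, then $Y$ was a lobe of $T_0$. If $x\in Y$, then $Y\cup X$ was a lobe of $T_0$, so $Y$ is adjacent to $T_2$; it is also adjacent to $X$. Hence $v$ stays good.

Let $v\in T_1$ be good and let $Y\ni v$ be a lobe of $T_1\cup X$. Then $Y$ contains a lobe of $T_1$ that is adjacent to $T_2$ and to the old $T_0$. If this lobe is adjacent to $X$, then $Y\supseteq X$ and $Y$ is adjacent to $x$. Hence $v$ stays good. Moreover, no lobe of $T_1\cup X$ lies inside $X$, as it would have at most two neighbors. So a set without bad lobes still has none after receiving $X$.

We perform such moves out of $T_0$ until it has no bad lobe, then out of $T_1$, and finally out of $T_2$. ∎

### 3.2 Balanced triples

In this subsection, $P$ is a patch with $n\ge2$ inner vertices. A triple is *balanced* if two of its sets each contain at least $n/60$ good vertices. We use two tools to find one.

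First, name the apexes $a,b,c$ in any order. A *split* is a partition $(L,R)$ of all vertices except $c$ such that $a\in L$, $b\in R$, and both $L+c$ and $R+c$ are 2-connected. If $(L,R)$ satisfies these conditions but misses some vertices, it extends to a split. This is because every component of the missing vertices has two neighbors in $L+c$ or two in $R+c$, and so provides an ear. For a split, the triple $(L,R,\{c\})$ is proper. Indeed, a lobe of $L$ is adjacent to $c$ by 2-connectivity, and it has a third neighbor, which lies in $R$.

Second, a *piece* is a connected set $H$ of inner vertices with exactly three neighbors. By Menger's theorem, three disjoint paths avoiding $H$ join the apexes to these neighbors. Contracting the paths and deleting all other vertices outside $H$ gives a patch $P_H$ with inner vertices $H$. Adding the three paths turns a triple of $P_H$ into a triple of $P$. Good vertices stay good, since every new lobe containing a vertex of $H$ contains an old lobe with that vertex.

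**Lemma 3.** *If $n<60$, then $P$ has a balanced triple.*

*Proof.* We need good vertices in two different sets. Suppose an apex $c$ has two inner neighbors. By Fact 1, the inner faces at $ac$ and $bc$ share only $c$. Their boundaries extend to a split with inner vertices on both sides.

Otherwise, each apex $p_i$ has a single inner neighbor $a_i$. These are distinct by Observation 1(i). The inner faces at the three outer edges contain $a_ia_{i+1}$-paths, which form a cycle by Fact 1. Let $T_i$ consist of $p_i$ and the $a_ia_{i+1}$-path without $a_{i+1}$. Then every $a_i$ is good. ∎

**Lemma 4.** *If $n\ge60$ and some piece $H$ satisfies $n/20\le|H|\le n/2$, then $P$ has a balanced triple.*

*Proof.* Start with three disjoint paths $T_i$ from $p_i$ to the neighbors $a_i$ of $H$, and add ears outside $H$ as long as possible. A remaining component other than $H$ would have one neighbor in each set, contrary to Observation 1(ii). So the sets cover everything but $H$.

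Every lobe of $T_i$ contains $a_i$, as this holds for the path and is preserved by adding ears. In particular, the lobes of $T_i$ are nested.

Some set, say $T_1$, has at least $n/6$ inner vertices. Let $X$ be its smallest lobe other than $\{a_1\}$. The set $X-a_1$ has at most two neighbors in $T_1$ and none in $H$. So it is adjacent to another set, say $T_2$. Add $H$ to $T_0$. Now every lobe of $T_1$ other than $\{a_1\}$ is adjacent to both other sets, and $T_1$ has at least $n/6-1$ good vertices. The vertices of $H$ are good as well, since $(H+a_0,\{a_1\})$ is a split of $P_H$. ∎

In the remaining case, we sweep through a central piece by splits.

**Lemma 5.** *If $n\ge60$ and no piece has size in $[n/20,n/2]$, then $P$ has a balanced triple.*

*Proof.* The set of all inner vertices is a piece. Let $H$ be a minimal piece with $|H|>n/2$. Every piece properly contained in $H$ is *small*, meaning that it has fewer than $n/20$ vertices. We work in $P_H$, with apexes $a,b,c$.

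Both $(\{a\},H+b)$ and $(H+a,\{b\})$ are splits. Choose a split $(L',R')$ with $|L'\cap H|<|H|/4$ and $L'$ maximal. Then choose a split $(L,R)$ with $L\supsetneq L'$ and $L$ minimal. We have $|L\cap H|\ge|H|/4$, and we are done if also $|R\cap H|\ge|H|/4$. So we may assume that $D=L\setminus L'$ has more than $|H|/2>n/4$ vertices.

An *$L$-ear* is an ear of $L'+c$ with interior in $D$, and an *$R$-ear* is an ear of $R+c$ with interior in $D$. We have:

$$\text{the interiors of an $L$-ear and an $R$-ear always intersect.}\tag{$*$}$$

Otherwise, we could add both ears and extend to a split strictly between the two chosen ones. Since $L+c$ and $R'+c$ are 2-connected, each component of $D$ contains ears of both kinds. Hence $D$ is connected.

By Fact 2, the edges leaving $D$ are cyclically ordered, and those to $L'$, to $R$ and to $c$ form three intervals. Only the last interval can be empty. Call the face between two consecutive such edges an *$L$-face* if they end in different vertices of $L'+c$, and define *$R$-faces* analogously. Faces of both kinds exist, and their boundaries contain $L$-ears and $R$-ears, respectively.

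*Step 1: One of the two kinds occurs only once.* Suppose the cyclic order is $F_1,\dots,F_s,F'_t,\dots,F'_1$, with $L$-faces $F_i$, $R$-faces $F'_j$, and $s,t\ge2$. By $(*)$, some $v\in D$ lies on $F_1$ and $F'_t$. The curve from $v$ through these two faces separates the $D$-vertices of $F_s$ from those of $F'_1$, except for $v$ itself. By $(*)$ again, $v$ lies on $F_s$ and $F'_1$, too.

Curves from $v$ through these four faces divide $D-v$ into four sectors. Let $K$ be a component of $D-v$. If $K$ lies in the sector between $F_1$ and $F_s$, it has two neighbors in $L'+c$. It then contains an $L$-ear that avoids the $R$-ear of $F'_1$, contradicting $(*)$. The sector between $F'_t$ and $F'_1$ is excluded in the same way.

In each of the other two sectors, the edges leaving $D$ reach at most one vertex of $L'+c$ and at most one of $R+c$. So $K$ is a small piece adjacent to $v$, $L'$ and $R$. Three such components would give a $K_{3,3}$ minor. Thus $|D|\le1+n/10<n/4$, a contradiction.

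*Step 2: The structure of $D$.* By symmetry, let $F$ be the only $R$-face. Then $D$ has exactly two neighbors $r_1,r_2$ in $R+c$. Let $Q$ be the ear from $r_1$ to $r_2$ along $F$. Using two disjoint paths in the 2-connected set $R+c$, extend $Q$ to a $bc$-path $\Pi$, say with $r_1$ before $r_2$.

Let $K$ be a component of $D-V(Q)$. All its neighbors lie in $L'$ or on $Q$. By $(*)$, it has at most one neighbor in $L'+c$. By Fact 1, it has a neighbor that is not on $F$. So $K$ has exactly one neighbor $\ell\in L'$, it has at least two neighbors on $Q$, and it is not adjacent to $c$.

We say that $K$ *spans* an edge of $Q$ if it has neighbors on both sides of that edge. Apply Observation 1(ii) to $L'$ and the two parts of $\Pi$. It shows that each edge is spanned by at most one component.

We claim that $K$ has fewer than $n/20$ vertices. Let $u,u'$ be its first and last neighbors on $Q$, and let $w$ lie strictly between them. Then $w$ is not adjacent to another component, as that component would span an edge at $w$. It is not adjacent to $L'$, by Observation 1(ii) applied to $K$ and $\{w\}$. Since $F$ has no chords, $K$ and the vertices between $u$ and $u'$ form a piece with neighbors $u,u',\ell$. This piece is not adjacent to $c$, so it differs from $H$ and is small.

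*Step 3: Cutting $Q$.* For an edge $e$ of $Q$, define a triple $(T_a,T_b,T_c)$ as follows. The set $T_a$ consists of $L'$ and the component spanning $e$, if there is one. The sets $T_b$ and $T_c$ consist of the two parts of $\Pi-e$, together with the other components attached to them.

As $e$ moves from $r_1$ to $r_2$, the number $|T_b\cap D|$ starts at $0$, grows by at most $1+n/20$ per step, and ends above $|D|-n/20$. Take the first edge $e=xy$ for which it is at least $|D|/3$, with $x\in T_b$. Then

$$|T_b\cap D|>n/12,\qquad |T_c\cap D|\ge\tfrac23|D|-1-\tfrac n{10}>\tfrac n{15}-1\ge\tfrac n{60}.$$

In particular, $x,y\in D$.

It remains to show that these vertices are good. Let $Y$ be a lobe of $T_b$ that meets $D$. It cannot lie inside a component $K$, since it would then have at most two neighbors. So $Y$ meets $\Pi$. Hence it contains $x$ and is adjacent to $y\in T_c$.

The set $Y\cap D$ has only one neighbor in $T_b$, namely $r_1$ if $r_1\in Y$, and otherwise the vertex that cuts off $Y$. Its only neighbor in $T_c$ is $y$. By Observation 1(i), it has a third neighbor, which lies in $T_a$. Thus $Y$ is not bad. The argument for $T_c$ is symmetric. ∎

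Lemmas 2–5 together prove the following theorem.

**Theorem 1.** *Every patch with $n\ge2$ inner vertices has a proper triple in which each set contains at most $59n/60$ inner vertices.*

## 4 Succinct Convex Greedy Drawings

We now prove our main result.

**Theorem 2.** *Every 3-connected plane graph with $n$ vertices has a strictly convex greedy drawing on a grid of side $n^{O(\log\log n)}$.*

The plan is as follows. We apply Theorem 1 recursively and draw the sets of each triple as tiny clusters at the corners of a triangle. Seen from a cluster, the rest of the graph then lies in only a few directions. We choose the triangles so that, for each such direction, the cluster has an outgoing edge that points roughly that way and does not overshoot (Sect. 4.1). Once the clusters are single vertices, this gives both greediness and the hypothesis of Fact 3 (Sects. 4.2 and 4.3).

### 4.1 Choosing directions

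Let $G$ be the given graph. Surround it by a counterclockwise triangle $p_0p_1p_2$, and join the $p_i$ without crossings to three distinct outer vertices. The result is a patch $G^+$.

Theorem 1 and Lemma 1 give a tree of *parts* $Z\subseteq V(G)$. The root is $V(G)$, the leaves are single vertices, and all depths are at most $m=\lceil60\ln n\rceil$. The *level* of a pair of vertices is the depth of the smallest part containing both.

The patch of a part $Z$ arises from $G^+$ by contracting connected sets $X_0,X_1,X_2$, with $p_i\in X_i$, that partition the vertices outside $Z$. An edge from $Z$ to $X_i$, oriented away from $Z$, is an *$i$-ray* of $Z$. By Fact 2, the 0-, 1- and 2-rays form three intervals in counterclockwise order. The face between the last 0-ray and the first 1-ray is the *01-corner* of $Z$, and these are its two rays. The other two corners are defined analogously.

Let $A_0,A_1,A_2$ be the children of $Z$, where $A_i$ belongs to the apex with index $i$. At most one of them is empty. A ray of a child is *old* if it is a ray of $Z$, and *new* otherwise. The next lemma holds equally for the other pairs of indices.

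**Lemma 6.** *If $A_0\ne\emptyset=A_1$, then $A_0$ inherits the 01-corner of $Z$ with both its rays. If $A_0,A_1\ne\emptyset$, then the 1-ray at the 12-corner of $A_0$ leads to $A_1$. Furthermore, there is an edge $e$ between $A_0$ and $A_1$, on a face $F(e)$ that contains rays of $Z$, such that one of the following holds.*

- *(a) $A_0$ has old 1-rays and $A_1$ has no old 0-rays. The child $A_0$ inherits the 01-corner of $Z$ with both its rays. The 01-corner of $A_1$ is $F(e)$, and its rays are $e$ and an old 1-ray.*
- *(b) The same holds with the indices 0 and 1 exchanged.*
- *(c) Neither $A_0$ has old 1-rays nor $A_1$ has old 0-rays. The face $F(e)$ is the 01-corner of $Z$ and of both children. Each child keeps one of its two rays and has $e$ as the other.*

*Proof.* Put $T_i=X_i\cup A_i$. By Fact 2, the edges between $T_0$ and $T_1$ form a sequence that starts with $p_0p_1$. No edge with an end in $A_0$ is followed later by an edge with an end in $X_0$. Otherwise, the latter edge and $p_0p_1$ could be closed through $X_0$ and $T_1$ to a cycle separating $A_0$ from $T_2$, although these two sets are adjacent. The same holds for $A_1$ and $X_1$.

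So the sequence consists of three groups. First come the $X_0X_1$-edges. Then come $A_0X_1$-edges, or $X_0A_1$-edges, or neither. Last come the $A_0A_1$-edges. A nonempty $A_0$ is adjacent to $T_1$, and likewise $A_1$ to $T_0$. Hence the last group is nonempty if both children are. Let $e$ be its first edge and $F(e)$ the face just before $e$.

The face after the first group is the 01-corner of $Z$. The 1-rays of $A_0$ form a final segment of the sequence, preceded by the 01-corner of $A_0$ and followed by its 12-corner. The 0-rays of $A_1$ behave analogously. Since every face contains at most two rays of $Z$, the three possibilities for the second group give (a)–(c). ∎

We call $e$ a *guide edge* and will choose a *normal* $g(e)$ for it. The *nominal direction* from $A_0$ to $A_1$ is $g(e)+90^\circ$, and the one from $A_1$ to $A_0$ is $g(e)-90^\circ$. The same rule applies to the pairs $(A_1,A_2)$ and $(A_2,A_0)$. An ordered pair of vertices, and in particular a ray, takes the nominal direction of the two siblings that separate it. The added edge to $p_i$ has nominal direction $i\cdot120^\circ$.

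The *target directions* of a part are the nominal directions from it to the other vertices of $G$. A part of depth $k$ has at most $2k$ of them.

To record overshooting, we let each ray carry a set of *blocked* directions, which is empty at the root. When we pass from $Z$ to a child, every old ray becomes additionally blocked in the directions to the child's siblings. A new ray to one sibling is blocked in the direction to the other sibling, if that sibling exists. Put

$$\delta=5^\circ/m,\qquad \mu=\delta/(4m),\qquad h_k=40^\circ-k\delta\in[35^\circ,40^\circ].$$

A ray is *trusted* for a direction $d$ if it is not blocked in $d$ and its nominal direction is within $90^\circ-\mu$ of $d$.

**Lemma 7.** *The normals can be chosen so that every part of depth $k$ has the following properties. They also hold after shifting all indices by $i$ and rotating all directions by $i\cdot120^\circ$.*

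- *(P1) Every 0-ray is trusted on $[-h_k,h_k]$.*
- *(P2) The 01-corner has an associated direction $g\in[h_k+\mu,\,120^\circ-h_k-\mu]$. Its 0-ray is trusted on $[0^\circ,g-\mu]$, and its 1-ray is trusted on $[g+\mu,120^\circ]$. No target direction lies in $(g-\mu,g+\mu)$.*
- *(P3) Each of these two rays is steep or flat. It is* steep *if its nominal direction is within $90^\circ-\mu$ of $g$. It is* flat *if it is a guide edge $e$ such that $F(e)$ is this corner, $g(e)=g$, and its nominal direction is $g-90^\circ$ for the 0-ray and $g+90^\circ$ for the 1-ray.*

*Moreover, a corner that is inherited, or divided as in case (c), keeps its direction. The normals of guide edges between children with indices 0 and 1 lie in $[35^\circ,85^\circ]$.*

*Proof.* At the root, we give the corners the directions $60^\circ$, $180^\circ$ and $300^\circ$. Now let $Z$ have depth $k<m$. Call a direction *free* if it differs by at least $\mu$ from every target direction of $Z$. Every closed interval of length $\delta-\mu=(4m-1)\mu$ contains a free direction.

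According to the cases of Lemma 6, the normal $g$ of the guide edge between $A_0$ and $A_1$ is chosen as follows:

- in case (a), a free direction in $[120^\circ-h_k,\;120^\circ-h_{k+1}-\mu]$;
- in case (b), a free direction in $[h_{k+1}+\mu,\;h_k]$;
- in case (c), the direction of the 01-corner of $Z$.

The other two pairs are treated in the same way. In every case, $g$ is free and $h_{k+1}+\mu\le g\le120^\circ-h_{k+1}-\mu$.

By symmetry, it suffices to check a nonempty $A_0$. The direction to $A_1$ lies in $[125^\circ,175^\circ]$, and it is at least $170^\circ$ in case (a). The direction to $A_2$ lies in $[185^\circ,235^\circ]$. These are the only new target directions and the only newly blocked ones.

*Property (P1).* The 0-rays lose no trust on $[-40^\circ,40^\circ]$. Old 1-rays exist only if $A_1$ is empty or case (a) holds, so they lose no trust on $[80^\circ,160^\circ]$. A new 1-ray has nominal direction $g+90^\circ$ and is trusted on $[g+\mu,185^\circ)$. This interval contains $[120^\circ-h_{k+1},120^\circ+h_{k+1}]$. The 2-rays are symmetric.

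*The 01-corner.* If it is inherited, it keeps its direction, and nothing in $[0^\circ,120^\circ]$ has changed. Otherwise, case (b) or (c) holds, the corner is $F(e)$, and we give it the direction $g$. Its 1-ray is $e$, which is flat and trusted on $[g+\mu,120^\circ]$. Its 0-ray is old. In case (c), this ray retains its properties. In case (b), we have $g\le h_k$, so by (P1) for $Z$ it is steep and trusted on $[0^\circ,g]$. The 20-corner is symmetric.

*The 12-corner.* If $A_1$ and $A_2$ are both nonempty, both rays are new. We give the corner a free direction in $[179^\circ,181^\circ]$. Both rays are steep and trusted as required.

Otherwise, say $A_2=\emptyset$. The 1-ray is new and not blocked, so it is trusted on $[120^\circ,205^\circ]$. The 2-ray is old and trusted on $[240^\circ-h_k,240^\circ]$. We choose a free direction in $[240^\circ-h_k,\;240^\circ-h_{k+1}-\mu]\subseteq[200^\circ,205^\circ]$. Again both rays are steep.

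In all cases, the new target directions differ by at least $4^\circ$ from the direction of the corner. ∎

### 4.2 Placing the vertices

Two flat rays at a corner are nominally collinear, so we perturb the guide edges. Put

$$\varepsilon=\frac{\mu}{10(n+3)},\qquad \lambda=\frac{\mu}{10^4},\qquad \eta=\frac{\varepsilon\lambda^m}{200}.$$

Walk around each inner face $F$ of $G^+$, keeping $F$ on the left, and number its edges $1,2,\dots$. Start with an added edge if $F$ has one, and otherwise with an edge of minimum level. This first edge is not a guide edge with face $F$, because $F(e)$ contains rays of the part that $e$ divides.

If a guide edge $e$ has number $j$ on $F(e)$, its *exact direction* is its nominal direction rotated by $j\varepsilon\le\mu/10$. The rotation is counterclockwise if $F(e)$ is a bounded face of $G$. It is clockwise if $F(e)$ is one of the three faces between $G$ and the added triangle.

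**Lemma 8.** *The vertices of $G$ can be placed on a grid with spacing $\eta$ so that the following hold.*

- *(i) For a pair $u,v$ of level $k$, we have $\lambda^k/8\le|uv|\le2\lambda^k$, and the direction from $u$ to $v$ is within $\mu/5$ of the nominal one.*
- *(ii) Every guide edge is within $\varepsilon/10$ of its exact direction.*

*Proof.* We first ignore the grid and draw the parts bottom-up. A part of depth $k$ will have diameter at most $2\lambda^k$, and all guide edges will have their exact directions. If a part has two children, we translate their drawings so that the guide edge has its exact direction and length $\lambda^k$.

Suppose there are three children. The exact directions from $A_0$ to $A_1$, from $A_1$ to $A_2$, and from $A_2$ to $A_0$ are within $25^\circ+\mu/10$ of $150^\circ$, $270^\circ$ and $30^\circ$. So they are the directions of the side vectors $w_0,w_1,w_2$ of a triangle whose angles lie between $9^\circ$ and $111^\circ$. Scale this triangle so that its longest side has length $\lambda^k$. Since $\sin9^\circ>1/7$, all sides are longer than $\lambda^k/7$.

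Within each child, take the vector from the head of the incoming guide edge to the tail of the outgoing one. Let $z$ be the sum of these three vectors, so $|z|\le6\lambda^{k+1}$. Write $-z=\alpha_0w_0+\alpha_1w_1$. Then $|\alpha_iw_i|\le7|z|\le42\lambda^{k+1}$. We can translate the children so that the guide edges become $(1+\alpha_0)w_0$, $(1+\alpha_1)w_1$ and $w_2$, since these vectors and $z$ sum to zero.

In both cases, every vector between two different children is within $46\lambda^{k+1}$ of a vector that has the corresponding exact direction and length in $[\lambda^k/7,\lambda^k]$. This proves the diameter bound.

Finally, round all vertices to the grid. The error grows to at most $50\lambda^{k+1}$. This gives the length bounds in (i) and an angular error of at most $400\lambda+\mu/10\le\mu/5$. Rounding turns an edge by at most $17\eta/\lambda^m\le\varepsilon/10$, which gives (ii). ∎

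### 4.3 Greediness and convexity

Let $\Gamma$ be the drawing from Lemma 8.

**Lemma 9.** *For any two vertices $s\ne t$, there is a neighbor $u$ of $s$ with $|st|-|ut|\ge\frac\mu4|su|$.*

*Proof.* Let $j$ be the level of $s,t$, and let $d$ be the nominal direction from $s$ to $t$. This is a target direction of the leaf $\{s\}$. By (P2), some ray $su$ of $\{s\}$ is trusted for $d$.

When $s$ was separated from $t$, all old rays and all rays to the third sibling were blocked in direction $d$. So $su$ is an edge of $G$, and $u$ lies in the part of depth $j+1$ that contains $t$ or in the one that contains $s$.

In the first case, $|st|-|ut|\ge\lambda^j/8-2\lambda^{j+1}$, while $|su|\le2\lambda^j$. This is more than we need.

In the second case, $|su|\le2\lambda^{j+1}\le16\lambda|st|$. By Lemma 8(i), the angle between $su$ and $st$ is at most $90^\circ-\mu/2$. Hence

$$|ut|^2\le|st|^2-2|st||su|\sin\tfrac\mu2+|su|^2\le|st|^2-\tfrac\mu2|st||su|,$$

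and so $|ut|\le|st|-\frac\mu4|su|$. ∎

**Lemma 10.** *The drawing $\Gamma$ is strictly convex.*

*Proof.* We verify the hypotheses of Fact 3.

*The outer cycle.* It consists of three paths, one on each corner of the root. Consider the path on the 01-corner. By Lemma 6, this corner is either inherited with its whole path by one child, or divided by a guide edge as in case (c). By induction, every edge of the path is a guide edge of this face with normal $60^\circ$.

Thus, in counterclockwise order, the three paths have nominal directions $150^\circ$, $270^\circ$ and $30^\circ$. Walk around $G$ clockwise, so that the three faces are on the left. By the choice of the exact directions and Lemma 8(ii), we turn right by at least $0.8\varepsilon$ at each interior vertex of a path. Where two paths meet, we turn right by $120^\circ\pm\mu$. The total turn is $360^\circ$, so the polygon is strictly convex.

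*The inner vertices.* Let $v$ be an inner vertex of $G$, and let $d$ be any direction. We need an edge at $v$ that forms an acute angle with $d$. If $d$ differs by at least $\mu$ from all three corner directions of $\{v\}$, then (P2) and Lemma 8(i) provide one.

So let $|d-g|<\mu$ for the direction $g$ of some corner. Let $e,e'$ be its rays in counterclockwise order.

Suppose $e$ is steep. If $d\le g+\mu/2$, then the nominal direction of $e$ is within $90^\circ-\mu/2$ of $d$. If $d\ge g+\mu/2$, the same holds for $e'$, since $e'$ is trusted for $g+\mu$. Either way, the actual angle is acute. The case that $e'$ is steep is symmetric.

Otherwise, both rays are flat. Walking with the corner on the left, we enter $v$ along $e'$ and leave along $e$. So the exact directions of $e$ and $e'$ are $g-90^\circ+(j+1)\varepsilon$ and $g+90^\circ+j\varepsilon$ for some $j$. By Lemma 8(ii), the two edges enclose an angle of at most $180^\circ-0.8\varepsilon$ that contains $d$. One of them forms an acute angle with $d$. ∎

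The drawing $\Gamma$ has diameter at most 2, so it fits on a grid of side $O(1/\eta)$. Since $1/\lambda=O(m^2)$ and $m=O(\log n)$, this is $n\cdot m^{O(m)}=n^{O(\log\log n)}$. Together with Lemmas 9 and 10, this proves Theorem 2.

## 5 Local Routing with Bounded Detour

Consider the following rule. A vertex $s$ forwards a message for $t$ to a neighbor $u$ that maximizes $(|st|-|ut|)/|su|$. The rule uses only the coordinates of $s$, of its neighbors, and of $t$.

**Theorem 3.** *In the drawing $\Gamma$, this rule routes every message along a distance-decreasing path of detour at most 40.*

*Proof.* By Lemma 9, each step reduces the distance to $t$ by at least $\mu/4$ times its own length. In particular, the message arrives.

Let $Z$ be the smallest part containing $s$ and $t$, and let $j$ be its depth. Since the distance to $t$ decreases, Lemma 8(i) shows that the route never leaves $Z$. For the same reason, it never leaves the child containing $t$ after entering it.

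Consider another child of $Z$. Between the first and the last visit to this child, the distance to $t$ drops by at most the child's diameter, which is at most $2\lambda^{j+1}$. So this portion of the route has length at most $8\lambda^{j+1}/\mu<\lambda^j/1000$, and it uses no edge between different children.

Hence the route reaches the child of $t$ after at most two such portions and two edges of length at most $2\lambda^j$. Summing over the levels $j,j+1,\dots$ gives a total length below $5\lambda^j\le40|st|$. ∎

## 6 Conclusion

We have shown that 3-connected planar graphs have drawings that are simultaneously greedy, strictly convex and succinct, and that support local routing with constant detour. The main tool is a decomposition of logarithmic depth in which every part keeps three sides and stays 3-connected.

We have not reached a polynomial grid, and that question of Da Lozzo et al. [6] remains open. The loss has a single source. In cases (a) and (b) of Lemma 7, the intervals of trusted directions shrink. With $\Theta(\log n)$ levels, we can afford a shrinkage of only $\Theta(1/\log n)$ per level. This forces a scaling factor of $1/\operatorname{polylog}n$ instead of a constant. Can the intervals be restored at constant cost, or is a superpolynomial grid sometimes necessary?

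Finally, our routes have bounded detour, but they need not be self-approaching. Which area is required for self-approaching or increasing-chord drawings of triangulations?
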